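\documentclass[12pt,a4paper,fleqn]{article}
\usepackage{a4wide,amsfonts,amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newcommand{\per}{\operatorname{per}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\large\bf On Chollet's conjecture for the permanent of a Hadamard product}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent{\bf Abstract:}
Chollet asked in 1982 whether $\per(A\circ B)\le\per A\,\per B$ for all positive semidefinite Hermitian matrices $A$ and $B$. We prove this inequality in every order. In probabilistic terms, it compares a vector of complex multiple integrals with the Gaussian vector having the same covariance. The proof rests on two estimates, each a sum of terms attached to a single component: a new lower bound for positive semidefinite permanents, and an entropy upper bound for nonnegative ones. Dominant correlations are handled through the positivity of contraction norms.\\

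\noindent{\bf Keywords:} Contractions; Gaussian moments; Hadamard product; Multiple integrals; Permanents.\\

\noindent{\bf 2020 Mathematics Subject Classification:} 15A15; 15A45; 60E15; 60G15.}

\section{Introduction}

Let $A=(a_{ij})$ be an $n\times n$ positive semidefinite Hermitian matrix, and let $X$ be a centered circular complex Gaussian vector with covariance $A$. By Wick's formula,
\begin{equation}\label{wick}
\per A:=\sum_{\pi\in\mathfrak S_n}\prod_{i=1}^n a_{i\pi(i)}=E|X_1\cdots X_n|^2 .
\end{equation}
Several determinantal inequalities hold for permanents in the reverse direction. Here is the analogue of Fischer's inequality, where $A_S$ denotes the principal submatrix indexed by $S$.

\begin{thm}[Lieb \cite{Lieb}]\label{lieb}
For every $S\subset\{1,\ldots,n\}$, $\per A\ge\per A_S\,\per A_{S^c}$.
\end{thm}

For the Hadamard product $A\circ B=(a_{ij}b_{ij})$, Oppenheim's inequality gives $\det(A\circ B)\ge\det A\det B$. Chollet \cite{Chollet} asked whether the reverse inequality holds for permanents; see the survey \cite{Zhang}. This was confirmed for $n=3$ in \cite{GH}, for $n=4$ in \cite{Hutch,Rodtes}, and for a few further orders and special classes. Two stronger conjectures would have implied it, namely Soules' permanent-on-top conjecture and the Bapat--Sunder inequality $\per(A\circ B)\le\per A\prod b_{ii}$. Both are false \cite{Shch,Drury}. The closest result we know that is valid in every order loses an exponential factor.

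\begin{thm}[consequence of \cite{AGOS}]\label{agos}
If $A$ and $B$ are positive semidefinite of order $n$, then $\per(A\circ B)\le e^{(1+\gamma)n}\per A\,\per B$, where $\gamma$ is Euler's constant.
\end{thm}

Our main result removes this factor.

\begin{thm}\label{main}
For every $n\ge1$ and all $n\times n$ positive semidefinite Hermitian matrices $A$ and $B$,
\[
\per(A\circ B)\le\per A\,\per B .
\]
\end{thm}

Iterating Theorem \ref{main} and using (\ref{wick}), we obtain a moment inequality for multiple integrals.

\begin{cor}\label{cor}
Let $X^{(1)},\ldots,X^{(q)}$ be independent centered circular Gaussian vectors in $\C^n$, and put $F_i=X_i^{(1)}\cdots X_i^{(q)}$. Let $Y$ be the centered circular Gaussian vector with the same covariance as $F$. Then $E|Y_1\cdots Y_n|^2\le E|F_1\cdots F_n|^2$.
\end{cor}

In a similar setting, Noreddine and Nourdin \cite{NN} compare a vector of multiple integrals with its Gaussian counterpart through quantities attached to single components. Their tool is an identity, going back to \cite{NP}, which expands the norm of a symmetrized product as a sum of squared contraction norms. For $n=2$, Corollary \ref{cor} is the nonnegativity of a joint fourth cumulant and follows from that identity. For general $n$ we bound both sides component by component, in terms of the squared contractions $|a_{ij}|^2={\rm Cov}(|X_i|^2,|X_j|^2)$, and we use Theorem \ref{lieb}, which the identity also yields, to remove pairs of strongly correlated components.

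The main new ingredient is the following lower bound. For $\sigma>1$ and $s\ge0$, set $\beta=1-1/\sigma$, $\xi=1/(\sigma(\sigma-1))$, and
\begin{gather*}
K(\sigma)=\sigma-1-\log\sigma,\qquad
\Lambda(\sigma)=(\sigma-1)e^{-\xi}-\int_\xi^\infty\frac{e^{-u}}u\,du,\\
g(s,\sigma)=\frac{s}{1+s}K(\sigma)-\Lambda(\sigma).
\end{gather*}
A {\it correlation matrix} is a positive semidefinite Hermitian matrix with unit diagonal.

\begin{thm}\label{lower}
Let $A$ be a correlation matrix and let $t_1,\ldots,t_n>0$. Put
\begin{equation}\label{si}
s_i=\sum_{j\ne i}|a_{ij}|^2\,\frac{t_j}{t_i},\qquad \sigma_i=1+t_i(1+s_i).
\end{equation}
Then $\log\per A\ge\sum_{i=1}^n g(s_i,\sigma_i)$.
\end{thm}

Lower bounds obtained from Jensen's inequality under a Gaussian law appear in \cite{AGOS,YP}. They lose a constant factor per row, even at $A=I$. We avoid this by first replacing each factor $|X_i|^2$ in (\ref{wick}) with a log-subharmonic weight that stays away from zero. Our upper bound follows the entropy proof of Br\'egman's theorem \cite{Rad}, in the form given by Anari and Rezaei \cite{AR}, with the exponents of Bristiel and Caputo \cite{BC}. Comparing the two bounds requires finitely many values of explicit functions, which are listed in Section \ref{sec-num}.

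Section \ref{sec-prel} collects preliminary facts, and Section \ref{sec-low} proves Theorem \ref{lower}. Section \ref{sec-up} establishes the upper bound and compares it with $g$. The proof of Theorem \ref{main} is completed in Section \ref{sec-main}.

\section{Preliminaries on Gaussian products}\label{sec-prel}

Let $Z$ be a standard complex Gaussian vector in $\C^n$. We write a correlation matrix as $a_{ij}=v_i^*v_j$ with unit vectors $v_i$, and take $X_i=v_i^*Z$. We set $c_{ij}=|a_{ij}|^2$ and $C=(c_{ij})=A\circ\bar A$. This is again a correlation matrix.

A homogeneous polynomial $P(Z)$ of degree $p$, with symmetric kernel $f$, is a complex multiple integral, and $E|P(Z)|^2=p!\|f\|^2$. Let $Q(Z)$ have degree $q$ and kernel $f'$. As in \cite{NP,NN}, sort the permutations of $p+q$ indices by the number $r$ of indices that leave the first block. This gives
\begin{equation}\label{contr}
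E|P(Z)Q(Z)|^2=p!\,q!\sum_{r=0}^{p\wedge q}\binom pr\binom qr\|f\otimes_r\bar f'\|^2 ,
\end{equation}
where $\otimes_r$ is the contraction of $r$ indices. Keeping only the term $r=0$ gives Theorem \ref{lieb}.

By the Cauchy--Schwarz inequality on $\mathfrak S_n$, we have $\per(A\circ B)^2\le\per(A\circ\bar A)\per(B\circ\bar B)$. A zero diagonal entry makes both sides of Theorem \ref{main} vanish, and otherwise we may rescale. It therefore suffices to prove, as Chollet observed, that
\begin{equation}\label{goal}
\per C\le(\per A)^2\quad\mbox{for every correlation matrix $A$.}
\end{equation}

Finally, differentiation gives
\begin{equation}\label{der}
K'=\beta,\qquad\Lambda'=\beta^2e^{-\xi},\qquad K(1+)=\Lambda(1+)=0 .
\end{equation}
The function $\beta e^{-\xi}$ increases with $\sigma$.

\section{Proof of Theorem \ref{lower}}\label{sec-low}

For $\sigma>1$, put $u_0=1/(\sigma-1)$ and
\[
f_\sigma(u)=\sigma^{-1}e^{\beta u}\quad(0\le u\le u_0),\qquad
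f_\sigma(u)=\beta e^{1/\sigma}u\quad(u\ge u_0).
\]
This function is continuous. The slope of $\log f_\sigma$ with respect to $\log u$ equals $\beta u\le1/\sigma$ below $u_0$, and $1$ above $u_0$. Hence $\log f_\sigma$ is a convex increasing function of $\log u$, and $f_\sigma(u)/u$ is nonincreasing. Let $U$ be a standard exponential variable. Direct integration gives
\begin{equation}\label{fs}
Ef_\sigma(U)=1,\qquad
E\log f_\sigma(\sigma U)=-\log\sigma+\beta E[\sigma U\wedge u_0]+E\log_+\frac{U}{\xi}=K(\sigma)-\Lambda(\sigma).
\end{equation}

\begin{lemma}\label{replace}
For all $\sigma_1,\ldots,\sigma_n>1$, one has $\per A\ge E\prod_i f_{\sigma_i}(|X_i|^2)$.
\end{lemma}
{\it Proof}. We replace the factors in (\ref{wick}) one at a time. At step $i$, let $\Xi(Z)$ be the product of the other factors. Each of them is either $|X_j|^2$ or $f_{\sigma_j}(|X_j|^2)$. Write $Z=X_iv_i+Z'$, with $Z'$ independent of $X_i$.

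The function $x\mapsto\log\Xi(xv_i+Z')$ is subharmonic on $\C$, and so is its exponential. Circular means of subharmonic functions increase with the radius. Therefore $\bar\Xi(u)=E[\Xi\mid|X_i|^2=u]$ is nondecreasing. The function $u-f_{\sigma_i}(u)$ changes sign once, from negative to positive, say at $u_*$. By (\ref{fs}),
\[
E\big[(U-f_{\sigma_i}(U))\bar\Xi(U)\big]\ge\bar\Xi(u_*)\,E[U-f_{\sigma_i}(U)]=0 .
\]
So the replacement does not increase the expectation.\fin

We can now prove Theorem \ref{lower}. Let $S=\sum_jt_jv_jv_j^*$, and let $\nu$ be the centered circular Gaussian law with covariance $I+S$. Under $\nu$, the variable $X_i$ has variance $1+v_i^*Sv_i=\sigma_i$. The relative entropy of $\nu$ with respect to the law of $Z$ is ${\rm tr}\,[S-\log(I+S)]$. Lemma \ref{replace}, Jensen's inequality under $\nu$, and (\ref{fs}) give
\[
\log\per A\ge\sum_i\big(K(\sigma_i)-\Lambda(\sigma_i)\big)-{\rm tr}\,[S-\log(I+S)].
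\]
The function $k(\lambda)=1-\lambda^{-1}\log(1+\lambda)=\int_0^1\frac{\lambda u}{1+\lambda u}du$ is concave. Applying Jensen's inequality to the spectral measure of $S$ at $v_i$, we get
\[
{\rm tr}\,[S\,k(S)]=\sum_it_i\,v_i^*k(S)v_i\le\sum_it_i\,k(\sigma_i-1)=\sum_i\frac{K(\sigma_i)}{1+s_i}.
\]
The theorem follows.\fin

\section{Permanents of nonnegative matrices}\label{sec-up}

\subsection{An upper bound, row by row}

For $k\ge2$, let $p_k=k\log k/\log k!$. Thus $p_2=2$, $p_3=1.83944\ldots$ and $p_4=1.74483\ldots$

\begin{lemma}\label{entropy}
Let $B$ be a nonnegative square matrix whose $i$th row $B_i$ has at most $k_i\ge2$ nonzero entries. Then $\per B\le\prod_i\|B_i\|_{p_{k_i}}$.
\end{lemma}
{\it Proof}. For a probability vector $P$ on $k$ points, set
\[
H(P)=-\sum_jP_j\log P_j,\qquad H^*(P)=-\sum_j(1-P_j)\log(1-P_j).
\]

1. We first show that $H^*\ge\kappa H$ for $k\ge3$, where $\kappa=(k-1)\log\frac k{k-1}/\log k$. We minimize $\sum_j\phi(P_j)$, with $\phi(x)=\kappa x\log x-(1-x)\log(1-x)$. Point masses give the value $0$. Any other minimizer has positive coordinates, because $\phi'(0+)=-\infty$.

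The function $\phi$ is first strictly convex, then strictly concave. So such a minimizer has at most one coordinate in the concave region, and its other coordinates are equal. It remains to study
\[
\Phi(y)=\phi(y)+(k-1)\phi\Big(\frac{1-y}{k-1}\Big),\qquad 1/k\le y\le1 .
\]
We have $\Phi(1/k)=\Phi'(1/k)=\Phi(1)=0$. Moreover $\Phi''(y)$ has the sign of $\kappa(k-2+y)-(k-1)y$, which decreases in $y$. So $\Phi$ is convex, then concave, and hence $\Phi\ge0$.

2. Order the $k$ points uniformly at random. Let $T_j$ be the mass of $j$ and of the points after it, and set $\Upsilon(P)=-E\sum_jP_j\log T_j$. We claim that $\Upsilon\ge\alpha_kH$, where $\alpha_k=1-1/p_k$. For $k=2$ this is an equality. For $k\ge3$, let $P^{(j)}$ be $P$ conditioned to avoid $j$. Conditioning on the first point and using induction, we get
\[
\Upsilon(P)=\frac1k\sum_j(1-P_j)\big[\Upsilon(P^{(j)})-\log(1-P_j)\big]
\ge\frac{(k-1)\alpha_{k-1}}kH(P)+\frac{1-\alpha_{k-1}}kH^*(P).
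\]
By step 1, the right-hand side is at least a constant times $H(P)$. All these inequalities are equalities at the uniform law, where $\Upsilon=\alpha_kH$. So the constant is $\alpha_k$.

3. We may assume $\per B>0$. Choose $\pi$ with probability $\prod_iB_{i\pi(i)}/\per B$, and let $P_i=(P_{ij})_j$ be the law of $\pi(i)$. Then $\log\per B=H(\pi)+\sum_{i,j}P_{ij}\log B_{ij}$.

Reveal the values $\pi(i)$ in an independent uniform order. Bound the conditional entropy of $\pi(i)$ by its cross entropy with $P_i$ conditioned on the unused columns. Given $\pi$, the induced order of the columns is uniform. Hence
\[
H(\pi)\le\sum_i\big[H(P_i)-\Upsilon(P_i)\big]\le\sum_iH(P_i)/p_{k_i}.
\]
We conclude with the inequality $H(P_i)/p+\sum_jP_{ij}\log B_{ij}\le\log\|B_i\|_p$.\fin

From now on, a {\it row} is a finitely supported nonnegative sequence $e=(e_j)$, with sum $|e|$. Zero entries are omitted from the notation. If $e$ has $k-1\ge1$ nonzero entries, set
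\[
\psi(e)=\frac1{p_k}\log\Big(1+\sum_je_j^{p_k}\Big),
\]
and put $\psi(0)=0$. Let $N(e)$ be the infimum of $\sum_v\mu_v\exp\psi(e^v)$ over all finite convex decompositions $e=\sum_v\mu_ve^v$. The permanent is linear in each row, so Lemma \ref{entropy} yields the following bound.

\begin{prop}\label{upper}
Let $B$ be a nonnegative matrix with unit diagonal, and let $e^{(i)}$ consist of the off-diagonal entries of its $i$th row. Then $\per B\le\prod_iN(e^{(i)})$.
\end{prop}

The function $N$ is convex and symmetric. Hence $N(e)\le N(e')$ whenever $e$ is majorized by $e'$, which we write $e\prec e'$. For instance, $N(e)\le\sqrt{1+|e|^2}$. Also, $e\prec(x,y)$ if $|e|=x+y$ and no entry of $e$ exceeds $x$.

\subsection{Comparison with the lower bound}\label{sec-num}

All numerical values below are evaluations of $g$ and $\psi$. The integral in $\Lambda$ equals $-\gamma-\log\xi-\sum_{k\ge1}(-\xi)^k/(k\,k!)$.

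Let $\mathcal L$ be the following curve in the $(s,\sigma)$-plane. It follows $\sigma=1+\sqrt{1.8s}$ for $0<s\le0.05$. It continues by straight segments through the points
\[
(0.05,1.3),\ (0.05,1.5),\ (0.2,1.5),\ (0.2,1.9),\ (0.4,1.9),\ (0.4,2.12).
\]
It ends with the ray $\sigma=1.8+0.8s$, $s\ge0.4$.

\begin{lemma}\label{light}
If $(s,\sigma)\in\mathcal L$ and $s\le0.4$, then $2g(s,\sigma)\ge\frac12\log(1+s^2)$.
\end{lemma}
{\it Proof}. On the first arc, $K\ge0.4(\sigma-1)^2=0.72s$ and $\xi\ge2.56$. By (\ref{der}),
\[
\Lambda/K\le\beta e^{-\xi}=(\sigma-1)^2\xi e^{-\xi}\le0.36s .
\]
So $2g\ge1.44s(0.95s-0.36s)\ge s^2/2$.

At the last five corners, $2g$ exceeds $0.0027$, $0.0252$, $0.0201$, $0.0816$ and $0.0769$ respectively. At $s=0.05$, $0.2$ and $0.4$, the function $\frac12\log(1+s^2)$ is below $0.0013$, $0.0197$ and $0.0743$. The corners are enough. Indeed, $g$ is concave in $s$, and $\log(1+s^2)$ is convex on $[0,1]$. By (\ref{der}), $g$ first increases and then decreases in $\sigma$.\fin

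On the ray, we write $G(s)=2g(s,1.8+0.8s)$.

\begin{lemma}\label{G}
The function $G$ is concave on $[1,\infty)$. It satisfies $G(s)>\ell(s):=0.337s-0.06$ on $[0.4,1]$, and $G(s)-\log(1+s/2)\ge0.12$ for $s\ge5$.
\end{lemma}
{\it Proof}. Put $r=1+s$, so that $\sigma=1+0.8r$. From (\ref{der}),
\begin{align*}
G'&=1.6(\beta-\beta^2e^{-\xi})-2(\log\sigma-\beta)/r^2,\\
G''&=\frac{1.28}{\sigma^2}\Big[1-e^{-\xi}(2-\sigma^{-2})+1.6(1-\beta)\sum_{k\ge0}\frac{\beta^k}{k+3}\Big].
\end{align*}
The bracket is at most $1-e^{-\xi}(2-\sigma^{-2})+1.6(\frac13-\frac\beta{12})$. This expression decreases with $s$. It is below $0.3$ at $s=0.4$ and below $-0.004$ at $s=1$. Hence $G''\le0.1$ on $[0.4,1]$, and $G''<0$ afterwards.

At $s=0.4$, $0.6$, $0.8$ and $1$, the function $G$ exceeds $0.0769$, $0.1429$, $0.2104$ and $0.2781$. So $G-\ell\ge0.0007$ at these points. Between them, $G$ falls below its chords by at most $0.0005$.

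For $s\ge5$ we have $\beta^2\ge0.68$ and $(\log\sigma-\beta)/r\le0.16$. Using $e^{-\xi}\le1$, we get $G'\ge2(0.68-0.16)/r>1/(s+2)$. Finally, $G(5)>1.378$.\fin

Let $\tilde G=\ell$ on $[0.4,1]$ and $\tilde G=\min(\ell,G)$ on $[1,\infty)$. This function is concave and is at most $G$. For a row with entries in $[0,1]$ and $|e|\ge0.4$, define the {\it margin} and the {\it gap} by
\[
m(e)=G(|e|)-\log N(e),\qquad d(e)=2\max_je_j-|e| .
\]
Margins will be estimated by two rules.

\medskip\noindent
{\bf (I)} Let $h(x)=e^x-1-x$, and fix a real number $\lambda$, called the {\it level}. If $e=\sum_v\mu_ve^v$ is a convex combination, then
\[
m(e)\ge\sum_v\mu_v\big[\tilde G(|e^v|)-\psi(e^v)-h(\psi(e^v)-\lambda)\big].
\]
If all $|e^v|\ge1$, we may use $G$ in place of $\tilde G$. This follows from concavity and the inequality $\log y\le\lambda-1+ye^{-\lambda}$.

\medskip\noindent
{\bf (II)} If $a\ge0.67$, then $x\mapsto G(a+x)-\psi(a,x)$ is concave on $[0.4,1]$. Indeed, $\psi(a,x)$ is convex in $x$ as long as $x^{p_3}\le(p_3-1)(1+a^{p_3})$.

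\medskip
Put
\[
D(d)=\max\{0,\ 0.06(d-0.4),\ 0.13d-0.059\}.
\]
This function is affine on $[0.4,0.5]$ and on $[0.5,1]$. In both tables, $\psi$ is rounded to four decimals and the last column is rounded down.

\begin{center}\small
\begin{tabular}{l|c|c}
\multicolumn{3}{c}{Table 1}\\
row & $\psi$ & $\tilde G+D-\psi$\\\hline
$V_1=(0.4)$&0.0742&0.0005\\
$V_2=(0.6,0.2)$&0.1992&0.0103\\
$V_3=(0.8,0.4)$&0.3341&0.0103\\
$V_4=(1,0.6)$&0.4738&0.0034\\
$V_5=(1,1)$&0.5973&0.0065\\
$W_1=(0.5)$&0.1116&0.0029\\
$W_2=(0.75,0.25)$&0.2779&0.0051\\
$W_3=(1,0.5)$&0.4479&0.0028\\
$P_1=(0.75)$&0.2231&0.0081\\
$P_2=(1)$&0.3466&0.0014
\end{tabular}\qquad
\begin{tabular}{l|c|c}
\multicolumn{3}{c}{Table 2}\\
row & $\psi$ & $G-\psi$\\\hline
$(0.85,0.43)$&0.3640&0.0082\\
$(0.85,0.495)$&0.3811&0.0126\\
$(0.85,0.67)$&0.4336&0.0176\\
$(0.85,0.85)$&0.4945&0.0149\\
$(1,0.67)$&0.4935&0.0063\\
$(1,0.78)$&0.5263&0.0085\\
$(1,0.85)$&0.5483&0.0087\\
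$(1,1)$&0.5973&0.0065\\
$(0.85,0.85,0.85)$&0.6771&0.0909\\
$(0.5,0.75,0.205)$&0.3876&0.0424\\
$(0.5,0.75,0.75)$&0.5272&0.0765\\
$(0.5,1,1)$&0.6840&0.0696\\
$(1,0.665,0.665)$&0.6261&0.0776\\
$(1,0.75,0.75)$&0.6685&0.0851\\
$(1,1,1)$&0.7945&0.0998\\
$(1,1,1,1)$&0.9575&0.1933\\
$(1,1,1,1,1)$&1.0965&0.2821
\end{tabular}
\end{center}

\begin{lemma}\label{rows}
Let $e$ have entries in $[0,1]$ and sum $s\ge0.4$. Then $m(e)\ge-D(d(e))$. If $s\ge2$, then
\begin{equation}\label{far}
m(e)\ge0.0065+0.07\min(s-2,1).
\end{equation}
\end{lemma}
{\it Proof}. Suppose first that $s\ge2$, and let $k=\lfloor s\rfloor$. Then $e$ is majorized by a convex combination of the rows made of $k$ ones and of $k+1$ ones. For $k=2,3,4$, apply (I) with $\lambda$ equal to $\psi$ of the first of these rows. The only nonzero $h$-term is below $0.021$, so Table 2 gives (\ref{far}). For $s\ge5$, the bound $j!^{1/j}\le(j+1)/2$ gives $N(e)\le1+s/2$, and Lemma \ref{G} applies.

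Now let $s\le2$. If $d(e)>0.4$, then $e\prec(c,s-c)$ with $c=\max_j e_j$. Otherwise $e$ is majorized by a point of the polygonal line $V_1V_2V_3V_4V_5$, on which $D=0$. So it is enough to consider the segment $V_4V_5$ and the triangle $V_1P_2V_4$. We cover them by the following cells, on each of which $D$ is affine.
\begin{center}
\begin{tabular}{l|c||l|c}
cells&$\lambda$&cells&$\lambda$\\\hline
$V_1W_1V_2$&0.10&$W_2V_3W_3$, \ $W_2P_2W_3$&0.376\\
$W_1W_2V_2$, \ $W_1P_1W_2$&0.183&$V_3W_3V_4$&0.43\\
$V_2W_2V_3$, \ $P_1P_2W_2$&0.31&$V_4V_5$&0.52
\end{tabular}
\end{center}
At every vertex of every cell, $h(\psi-\lambda)$ is smaller than the last column of Table 1. Rule (I) gives the result.\fin

So only rows with gap larger than $0.4$ can have a negative margin. The next lemma identifies the rows that will compensate for them. Set
\[
\rho_0(c,b)=0.58+0.75c-1.1b .
\]

\begin{lemma}\label{center}
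Let $c\le1$, $b\ge0$ and $d=c-b>0.4$. Let $e$ have one entry equal to $c$. Suppose that its other entries are at most $\max(1-d^2,0.4)$ and have sum $\rho\ge\rho_0(c,b)$. Then
\[
m(e)\ge\begin{cases}
D(d)+0.046(1-c)&\mbox{if }d\ge0.5,\\
2D(d)&\mbox{if }d<0.5,\ c\le0.85,\\
D(d)&\mbox{if }d<0.5,\ c>0.85 .
\end{cases}
\]
\end{lemma}
{\it Proof}. Write $s=c+\rho$. Note that $\rho_0\ge1.02-0.35c\ge0.67$.

1. {\it The case $d\ge0.5$.} The required bound $R(c,d)$ is affine, and $R(c,d)\le R(c,c)=0.084c-0.013$. If $\rho\ge2$, then (\ref{far}) gives $m(e)\ge0.0065+0.07c\ge R(c,c)$.

If $1.5\le\rho\le2$, then $e\prec(c,\rho/2,\rho/2)$. Apply (I) at level $0.68$ to the four rows $(c',x,x)$ with $c'\in\{0.5,1\}$ and $x\in\{0.75,1\}$. By Table 2, the bracket in (I) exceeds $R(c',c')$ for each of them. Hence $m(e)\ge R(c,c)$.

It remains to treat $\rho_0\le\rho\le1.5$. The point $(c,d)$ lies in the triangle with vertices $(1,0.5)$, $(0.5,0.5)$ and $(1,1)$. To these vertices we attach the rows
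\[
(1,0.78,0),\qquad(0.5,0.75,0.205),\qquad(1,0.665,0.665).
\]
The corresponding convex combination has the form $(c,x,\rho_0-x)$, with
\[
x\ge0.75-0.17(d-0.5)\ge\max(1-d^2,0.4).
\]
Combining it with $(c,0.75,0.75)$, we obtain a row $(c,x',\rho-x')$ in which $x'$ satisfies the same lower bound. This row majorizes $e$.

At level $0.53$, the brackets in (I) for the three rows above exceed $0.006$, $0.029$ and $0.071$. These are the values of $R$ at the three vertices. The brackets for $(0.5,0.75,0.75)$ and $(1,0.75,0.75)$ exceed $R(0.5,0.5)$ and $R(1,1)$. Hence $m(e)\ge R(c,d)$.

2. {\it The case $d<0.5$, $c\le0.85$.} All entries are at most $0.85$. Moreover,
\[
s\ge1.02+0.65c\ge1.28,\qquad 2D(d)\le0.12\,(\min(c,0.5)-0.4).
\]
If $s\le1.7$, then $e\prec(0.85,s-0.85)$. By (II) and Table 2, $m(e)$ is at least the piecewise linear function with values $0$, $0.012$, $0.012$ at $s=1.28$, $1.345$, $1.7$. This is enough.

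If $1.7\le s\le2.55$, then $e\prec(0.85,0.85,s-1.7)$, and (I) at level $0.5$ gives $m(e)\ge0.012$. For larger $s$, use (\ref{far}).

3. {\it The case $d<0.5$, $c>0.85$.} It suffices to show that $m(e)\ge0.006$. If $\rho\le0.85$, then $e\prec(c,\rho)$. Apply (II) in each variable on the rectangle $[0.85,1]\times[0.67,0.85]$, whose corners appear in Table 2. If $\rho>0.85$ and $s\le2$, then $e\prec(1,s-1)$, and we apply (II) between $(1,0.67)$ and $(1,1)$. If $s\ge2$, use (\ref{far}).\fin

\section{Proof of Theorem \ref{main}}\label{sec-main}

Suppose that (\ref{goal}) fails, and let $A$ be a counterexample of minimal order $n$. Every row of $A$ has a nonzero off-diagonal entry, since otherwise that index could be deleted.

\subsection{Choice of the weights}

Along $\mathcal L$, put $t=(\sigma-1)/(1+s)$ and $y=st$. The quantity $y$ increases continuously and strictly from $0$ to $\infty$. So $t=\chi(y)$ for a continuous function $\chi:(0,\infty)\to(0,0.8]$. We have $\chi=0.8$ exactly on the final ray, and $\chi(y)/y\to\infty$ as $y\to0$. For small $\varepsilon>0$, the map
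\[
(t_i)\longmapsto\Big(\chi\Big(\sum_{j\ne i}c_{ij}t_j\Big)\Big)_i
\]
therefore sends $[\varepsilon,0.8]^n$ into itself. By Brouwer's theorem it has a fixed point. For this choice of weights, every point $(s_i,\sigma_i)$ defined by (\ref{si}) lies on $\mathcal L$.

Put $w_i=t_i/0.8$. We call $i$ {\it full} if $w_i=1$, and {\it light} otherwise. Full indices have $s_i\ge0.4$, and light indices have $s_i\le0.4$. Let $e^{(i)}=(c_{ij}w_j/w_i)_{j\ne i}$, a row of sum $s_i$. Conjugation by a diagonal matrix preserves the permanent. So Theorem \ref{lower} and Proposition \ref{upper} give
\begin{equation}\label{sum}
0>2\log\per A-\log\per C\ge\sum_im_i,\qquad m_i:=2g(s_i,\sigma_i)-\log N(e^{(i)}).
\end{equation}

If $i$ is light, then $m_i\ge0$ by Lemma \ref{light}. If $i$ is full, then $e^{(i)}$ has entries in $[0,1]$ and $m_i=m(e^{(i)})$. We call a full index $i$ a {\it leaf} if its gap $d_i=d(e^{(i)})$ exceeds $0.4$. By Lemma \ref{rows},
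\begin{equation}\label{leaf}
m_i\ge-D(d_i)\ \mbox{ if $i$ is a leaf},\qquad m_i\ge0\ \mbox{ otherwise.}
\end{equation}

\subsection{The center of a leaf}

Let $i$ be a leaf. Its {\it center} is the index $j$ carrying the largest entry of $e^{(i)}$. Since $s_j\ge c_{ij}>0.4$, the index $j$ is full. Write
\[
U=\{1,\ldots,n\}\setminus\{i,j\},\quad c=c_{ij},\quad b=\sum_{k\in U}c_{ik}w_k,\quad\rho=\sum_{k\in U}c_{jk}w_k .
\]
Then $d_i=c-b$. We now check that $e^{(j)}$ satisfies the assumptions of Lemma \ref{center}.

\begin{lemma}\label{geom}
For $k\in U$, one has $c_{jk}w_k\le\max(1-d_i^2,0.4)$.
\end{lemma}
{\it Proof}. If $k$ is light, then $c_{jk}\le s_k\le0.4$. If $k$ is full, then $c_{ik}\le b$, and
\[
d_i\le c_{ij}-c_{ik}\le\|v_jv_j^*-v_kv_k^*\|_{op}=\sqrt{1-c_{jk}}.
\]
\fin

\begin{lemma}\label{delete}
One has $\rho>\rho_0(c,b)$.
\end{lemma}
{\it Proof}. 1. By Theorem \ref{lieb}, that is, by (\ref{contr}), we have $\per A\ge(1+c)\per A_U$. The minimality of $n$ then gives
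\begin{equation}\label{ratio}
\per C>(1+c)^2\per C_U .
\end{equation}

2. Let $T\subset U$, $k\in T$ and $a,a'\in\{i,j\}$. Set
\[
y_T(k,a)=\sum c_{k_1k_2}\cdots c_{k_{l-1}k_l}c_{k_la}\,\frac{\per C_{T\setminus\{k_1,\ldots,k_l\}}}{\per C_T},\qquad
q_T(a',a)=\sum_{k\in T}c_{a'k}\,y_T(k,a).
\]
The first sum runs over all sequences $k=k_1,\ldots,k_l$ of distinct elements of $T$, with $l\ge1$.

Let $Q_{kk'}$ be the permanent of the submatrix of $C$ with rows $T\setminus\{k'\}$ and columns $T\setminus\{k\}$, divided by $\per C_T$. Then $y_T(k,a)=\sum_{k'}Q_{kk'}c_{k'a}$. By Wick's formula, $Q$ is a Gram matrix. Also $Q_{kk}\le1$, because $C$ is nonnegative with unit diagonal. Hence $q_T$ is symmetric, and
\[
y_T(k,a)\le\sqrt{q_T(a,a)},\qquad
y_T(k,a)\le c_{ka}+\sum_{k'\in T\setminus\{k\}}c_{kk'}\,y_{T\setminus\{k\}}(k',a).
\]
The first bound is the Cauchy--Schwarz inequality. The second comes from removing the first step of the path.

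Put $q^*=\max_Tq_T(a,a)$ and $M=\max(1,\sqrt{q^*})$. We show by induction on $|T|$ that $y_T(k,a)\le Mw_k$. For full $k$ this follows from the first bound. For light $k$, the second bound and $w_a=1$ give $y_T(k,a)\le Ms_kw_k\le0.4Mw_k$. In both cases we have in fact proved that
\[
y_T(k,a)\le\max(\sqrt{q^*},0.4)\,w_k .
\]

Write $\hat b=\max(b,0.4)$ and $\hat\rho=\max(\rho,0.4)$. For $a=i$ we get $q^*\le b\max(\sqrt{q^*},0.4)$, so that $\max(\sqrt{q^*},0.4)\le\hat b$. The case $a=j$ is the same, with $\hat\rho$ in place of $\hat b$. Consequently, for all $T$,
\[
q_T(i,i)\le b\hat b,\qquad q_T(j,j)\le\hat\rho^2,\qquad q_T(i,j)=q_T(j,i)\le b\hat\rho .
\]

3. In a permutation of $\{1,\ldots,n\}$, follow $i$ and $j$ until their first return to $\{i,j\}$. Either each returns to itself, or they are exchanged. Summing over the two paths one after the other, we obtain
\[
\frac{\per C}{\per C_U}\le(1+b\hat b)(1+\hat\rho^2)+(c+b\hat\rho)^2 .
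\]
Suppose that $\rho\le\rho_0$. Then $\hat\rho\le\rho_0$, and (\ref{ratio}) implies
\[
J:=(1+b\hat b)(1+\rho_0^2)+(c+b\rho_0)^2-(1+c)^2>0 .
\]
We show that this is impossible. For fixed $b\in[0,0.6]$, the quantity $J$ is convex in $c$. So we only need to consider $c=1$ and $c=b+0.4$.

If $c=1$ and $b\le0.4$, then
\[
J=-0.2311+0.84156b-0.3915b^2-2.442b^3+1.21b^4\le-0.2311+0.842b-1.958b^3<0 .
\]
If $c=1$ and $b\ge0.4$, then $J=(b+\rho_0)^2+2(b\rho_0)^2-2\le1.29^2+2(0.403)^2-2<0$.

If $c=b+0.4$, then
\[
J=\begin{cases}
-0.0256-b\,(1.20224-2.1305b+1.267b^2-0.1225b^3)&(b\le0.4),\\
-0.0256-b\,(1.912-4.1513b+1.932b^2-0.245b^3)&(b\ge0.4).
\end{cases}
\]
Each bracket is decreasing on its interval and positive at the right endpoint. So $J<0$ in all cases.\fin

\subsection{Conclusion}

We first count the leaves that share a center $j$. Suppose there are three of them. Their Gram matrix is $I+M$, where $M$ has trace zero. The number $B=\|M\|_{HS}^2$ is at most the sum of their three values of $b$. The sum of their three values of $c$ is at most the largest eigenvalue of $I+M$, hence at most $1+\sqrt{2B/3}$. The sum of their gaps is then at most
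\[
1+\sqrt{2B/3}-B\le7/6<3\times0.4,
\]
which is impossible.

Suppose next that $j$ has two leaves $i$ and $i'$. Denote their parameters by $(c,b,d)$ and $(c',b',d')$, with $d\ge d'$. We have $c+c'\le1+|a_{ii'}|$ and $|a_{ii'}|^2\le\min(b,b')$. Therefore
\[
d+d'\le9/8,\qquad c+d'\le5/4 .
\]
In particular, $c<0.85$ and $d'\le0.5625$. It follows that
\[
D(d')\le D(d),\qquad D(d')\le0.046(d'-0.25)\le0.046(1-c).
\]

By Lemmas \ref{geom} and \ref{delete}, we may apply Lemma \ref{center} to $e^{(j)}$, using the leaf with the larger gap. Whether $j$ has one leaf or two, we obtain
\[
m_j\ge\sum_{i\ \text{leaf with center}\ j}D(d_i).
\]
Apply this inequality to every center, and apply (\ref{leaf}) to every index that is not a center. Each leaf has exactly one center, so $\sum_im_i\ge0$. This contradicts (\ref{sum}). Hence (\ref{goal}) holds, and Theorem \ref{main} is proved.\fin

\begin{thebibliography}{99}\small
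\bibitem{AGOS} N. Anari, L. Gurvits, S. Oveis Gharan and A. Saberi (2017). Simply exponential approximation of the permanent of positive semidefinite matrices. {\it Proc. 58th FOCS}.
\bibitem{AR} N. Anari and A. Rezaei (2019). A tight analysis of Bethe approximation for permanent. {\it Proc. 60th FOCS}.
\bibitem{BC} A. Bristiel and P. Caputo (2024). Entropy inequalities for random walks and permutations. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 60}.
\bibitem{Chollet} J. Chollet (1982). Is there a permanental analogue to Oppenheim's inequality? {\it Amer. Math. Monthly} {\bf 89}.
\bibitem{Drury} S. W. Drury (2016). A counterexample to a question of Bapat and Sunder. {\it Electron. J. Linear Algebra} {\bf 31}.
\bibitem{GH} R. J. Gregorac and I. R. Hentzel (1987). A note on the analogue of Oppenheim's inequality for permanents. {\it Linear Algebra Appl.} {\bf 94}.
\bibitem{Hutch} G. Hutchinson (2021). An elementary proof of Chollet's permanent conjecture for $4\times4$ real matrices. {\it Special Matrices} {\bf 9}.
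\bibitem{Lieb} E. H. Lieb (1966). Proofs of some conjectures on permanents. {\it J. Math. Mech.} {\bf 16}.
\bibitem{NN} S. Noreddine and I. Nourdin (2011). On the Gaussian approximation of vector-valued multiple integrals. {\it J. Multivariate Anal.} {\bf 102}.
\bibitem{NP} D. Nualart and G. Peccati (2005). Central limit theorems for sequences of multiple stochastic integrals. {\it Ann. Probab.} {\bf 33}.
\bibitem{Rad} J. Radhakrishnan (1997). An entropy proof of Bregman's theorem. {\it J. Combin. Theory Ser. A} {\bf 77}.
\bibitem{Rodtes} K. Rodtes (2024). Chollet's permanent conjecture for $4\times4$ matrices. {\it Linear Multilinear Algebra} {\bf 72}.
\bibitem{Shch} V. S. Shchesnovich (2016). The permanent-on-top conjecture is false. {\it Linear Algebra Appl.} {\bf 490}.
\bibitem{YP} C. Yuan and P. A. Parrilo (2022). Maximizing products of linear forms, and the permanent of positive semidefinite matrices. {\it Math. Program.} {\bf 193}.
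\bibitem{Zhang} F. Zhang (2016). An update on a few permanent conjectures. {\it Special Matrices} {\bf 4}.
\end{thebibliography}

\end{document}
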